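\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{Formation of singularity from arbitrarily weak compression for the non-isentropic compressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the one-dimensional Euler equations for a polytropic gas with large data and entropy of finite total variation. If the velocity at $+\infty$ does not exceed the velocity at $-\infty$, we prove that every non-stationary classical solution breaks down in finite time. Thus Lax's criterion holds in this class with no threshold on the strength of the compression. If the velocity increases by $\Delta>0$, a compression of order $\sqrt\Delta$ suffices. The condition $S_x\in L^1$ is sharp among the Lebesgue spaces: we construct smooth, time-periodic, spatially localized solutions with $S_x\in L^q$ for every $q>1$.
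\end{abstract}

\section{Introduction}

The one-dimensional flow of a polytropic ideal gas is governed, in Lagrangian coordinates, by
\begin{equation}\label{euler}
\tau_t-u_x=0,\qquad u_t+p_x=0,\qquad S_t=0,\qquad p=Ke^{S/c_v}\tau^{-\gamma},
\end{equation}
as long as it is $C^1$. The unknowns are the specific volume $\tau=1/\rho>0$, the velocity $u$ and the entropy $S=S(x)$. The numbers $K,c_v>0$ and $\gamma>1$ are fixed. A subscript $0$ denotes initial values. By a \emph{global solution} we mean a $C^1$ solution on $[0,\infty)\times\R$ with $\tau>0$. A solution is \emph{stationary} if $u$ and $p$ are constant. We ask which initial data have global solutions.

Following Chen \cite{Chen}, we call a solution compressive at a point if one of
\[
\alpha=u_x+p_x/c,\qquad \beta=u_x-p_x/c,\qquad\text{where } c=\sqrt{-p_\tau},
\]
is negative there. For constant entropy, a singularity forms exactly when the data are compressive somewhere. This is Lax's criterion \cite{Lax}, completed for large data and all $\gamma>1$ in \cite{CPZ}. For larger systems there are the small data theorems of John \cite{John} and Liu \cite{Liu}. In three dimensions, Sideris \cite{Sid} proved breakdown under integral conditions on the data, and Klainerman, Wang, Yang and Yu \cite{KWYY} recently proved it for all small, compactly supported, irrotational and isentropic disturbances.

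For large data with varying entropy, Chen \cite[Theorem 1.4]{Chen} showed that a singularity forms if a weighted version of $\alpha$ or $\beta$ is initially below a negative threshold. He assumed bounds on the density for all time. Chen, Young and Zhang \cite{CYZ} and Chen, Pan and Zhu \cite{CPZ} replaced these bounds by the finiteness of the total variation of $S$, and Chen, Chen and Zhu \cite{CCZ} allowed a far-field vacuum. All these theorems keep the threshold, so they say nothing about weak waves on a given large entropy profile. Below the threshold, Pan and Zhu \cite{PZ} proved breakdown for certain data. Chen and Young \cite{CY} showed that a shock-free solution with monotone entropy and data constant outside an interval either stops interacting or contains an asymptotic vacuum. On the other hand, a weak compression can disappear without breaking \cite{CY,CCZ}, and Temple and Young \cite{TY} found solutions that are periodic in both space and time.

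We show that the threshold is governed by the expansion of the gas at infinity,
\[
\Delta=\liminf_{x\to+\infty}u_0(x)-\limsup_{x\to-\infty}u_0(x).
\]
Our assumptions concern only the initial data.

\medskip\noindent
\emph{Assumption 1.} The functions $u_0$, $\rho_0>0$ and $S$ are $C^1$, both $u_0$ and $\rho_0$ are bounded, and $S_x\in L^1(\R)$.

\smallskip\noindent
\emph{Assumption 2.} The first derivatives of the data are bounded, and $\inf\rho_0>0$.

\begin{theorem}\label{T1}
Let $\gamma>1$, and let Assumptions 1 and 2 hold.
\begin{enumerate}
\item[(a)] Suppose $\Delta\le0$. Then $\|u_x\|_\infty+\|p_x\|_\infty$ blows up in finite time unless $u_0$ and $p_0$ are both constant. Equivalently, it blows up if and only if the data are compressive somewhere.
\item[(b)] Suppose $\Delta>0$, the data are $C^2$, and $S_{xx}$ is bounded. There is a constant $N$, depending only on the gas, the profile $S$, $\sup|u_0|$, $\sup\rho_0$ and $\inf\rho_0$, such that the same blowup occurs if initially $\min(\alpha,\beta)<-N\sqrt\Delta$ somewhere.
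\end{enumerate}
\end{theorem}

Part (a) covers every decaying perturbation of a stationary solution, every periodic $u_0$, and every gas initially at rest. It needs no smallness, no monotonicity of $S$, and no second derivative of $S$.

Theorem \ref{T1} comes from a theorem on global solutions, in which a far-field vacuum is allowed. With the variables $m,z$ of \cite{Chen}, put
\[
m=e^{\frac S{2c_v}},\qquad z=\frac{2\sqrt{K\gamma}}{\gamma-1}\tau^{-\frac{\gamma-1}2},\qquad
a=m^{\frac1\gamma},\qquad h=m^{\frac{\gamma-1}\gamma}z .
\]
Then $h$ is a constant multiple of $p^{(\gamma-1)/(2\gamma)}$, and $a=a(x)$ has positive limits $a_\pm$ at $\pm\infty$. Let $M_0=\sup(|u_0|+ah_0)$.

\begin{theorem}\label{T2}
Let Assumption 1 hold, and suppose that a global solution exists.
\begin{enumerate}
\item[(i)] The data $(u_0,h_0)$ have limits $(u_\pm,h_\pm)$ at $\pm\infty$, and
\begin{equation}\label{noshock}
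\Delta=u_+-u_-\ \ge\ \max\{a_+(h_+-h_-),\ a_-(h_--h_+)\}\ \ge 0.
\end{equation}
\item[(ii)] There is a constant $C$, depending only on the gas and on $S$, such that the oscillations over $[0,\infty)\times\R$ satisfy
\[
\max(h_+,h_-)\,(\osc u+\osc h)\le CM_0\,\Delta .
\]
\item[(iii)] If $\Delta=0$, the solution is stationary.
\end{enumerate}
\end{theorem}

Inequality \eqref{noshock} says that the Riemann problem for the two far-field states is solved without shocks. It is sharp, as we show at the end of Section \ref{far}. The hypothesis on the entropy is sharp in the following sense.

\begin{theorem}\label{T3}
For every $\gamma>1$, system \eqref{euler} has a non-stationary $C^\infty$ solution on $\R^2$ which is $2\pi$-periodic in $t$ and has $u_0\equiv0$. There are constants $\bar p>0$ and $\bar S$ such that $u$, $p-\bar p$ and all their derivatives decay faster than any power of $|x|$, uniformly in $t$, and
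\[
\partial_x^j(S-\bar S)=O(|x|^{-1+\epsilon})\qquad\text{for all } j\ge0 \text{ and } \epsilon>0 .
\]
In particular $S_x\in L^q$ for every $q>1$.
\end{theorem}

When $\Delta>0$ we do not obtain a necessary and sufficient condition, and we do not claim that the exponent $\frac12$ in Theorem \ref{T1}(b) is optimal.

The paper has seven sections. Section 2 fixes the coordinates. In Section 3 we prove that the outgoing waves of a global solution are rarefactions. For data that are constant outside an interval, this observation is the starting point of \cite{CY}. Section 4 treats the far-field states, and Section 5 shows that the outgoing waves control the whole solution. Theorems \ref{T1} and \ref{T3} are proved in Sections 6 and 7.

\section{Equations and Coordinates}

Assumption 1 is in force in Sections 2--6. Unless stated otherwise, the positive constants $C$ and $\delta_j$ depend only on the gas and on $S$. Set
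\[
d=\frac{\gamma+1}{\gamma-1},\qquad \nu=\frac d2,\qquad w=mz=ah,\qquad b=\frac{a_x}a,\qquad
\eps(X)=\int_{|x|\ge X}|b|\,dx .
\]
With positive constants $K_p$ and $K_c=(d+1)K_p$ we have, as in \cite[Section 2]{Chen},
\[
p=K_ph^{d+1},\qquad c=K_ch^d/a,\qquad c\tau=\tfrac{\gamma-1}2w ,
\]
and \eqref{euler} becomes
\begin{equation}\label{uw}
u_x+w_t/c=0,\qquad w_x+u_t/c=bw .
\end{equation}
Let $s=u+w$ and $r=u-w$, so that $|u|+w=\max(s,-r)$. We parametrize the forward and backward characteristics $dx/dt=\pm c$ by $x$. Then
\begin{equation}\label{sr}
\frac{ds}{dx}=bw\quad\text{(forward)},\qquad \frac{dr}{dx}=-bw\quad\text{(backward)}.
\end{equation}
For any constants $\bar u,\bar h$, we also have, along the respective characteristics,
\begin{equation}\label{sigma}
\frac{d\sigma_\pm}{dx}=-\frac b2\,\sigma_\mp,\qquad\text{where }\ \sigma_\pm=a^{-1/2}\big(u-\bar u\pm a(h-\bar h)\big).
\end{equation}

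The reflection $(x,u)\mapsto(-x,-u)$ exchanges $s$ and $-r$, so every statement below has a mirror image. Adding a constant to $u$, or replacing $(u,h)$ by $\lambda(u,h)(\lambda^dt,x)$ with $\lambda>0$, gives a solution with the same entropy.

A global solution has $|u|+w$ bounded on each strip $[0,T]\times\R$. To see this, take $X>0$ with $\eps(X)\le\frac14$, and let $\bar c$ be an upper bound for $c$ when $w\le2M_0$. Consider a triangle $X+\bar ct\le x\le R-\bar ct$. As long as $|u|+w\le2M_0$ in it, characteristics traced to the past stay in it, and \eqref{sr} improves the bound to $\frac32M_0$. So the bound holds in the whole triangle. Let $R\to\infty$ and reflect; the rest of the strip is compact.

Consequently the forward and backward characteristics $\Gamma^+_\xi$ and $\Gamma^-_\eta$, issued from $(0,\xi)$ and $(0,\eta)$, exist for all time. Each family foliates the half-plane. We call $\xi(t,x)$ and $\eta(t,x)$ the labels of the point $(t,x)$.

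We will also use $x$ as the evolution variable.

\begin{lemma}\label{side}
Let $X,\bar h>0$ and $0<\delta\le\delta_1$. If $|u-\bar u|+|h-\bar h|\le\delta\bar h$ for $x=X$ and $t_1\le t\le t_2$, then $|u-\bar u|+|h-\bar h|\le C\delta\bar h$ for
\[
|x|\le X,\qquad t_1+CX\bar h^{-d}\le t\le t_2-CX\bar h^{-d}.
\]
\end{lemma}

\begin{proof}
Let $\mu=C\bar h^{-d}$ be an upper bound for $1/c$ when $h\ge\bar h/2$. Consider the region $t_1+\mu(X-x)\le t\le t_2-\mu(X-x)$, $|x|\le X$, and let $x$ decrease from $X$. As long as $h\ge\bar h/2$, characteristics followed to the right stay in the region and end on $x=X$. Gronwall's inequality for the maximum of $|\sigma_\pm|$ on vertical sections then gives $|\sigma_\pm|\le Ce^{\|b\|_1/2}\delta\bar h$. For small $\delta_1$ this implies $h\ge\frac34\bar h$, so the estimate holds throughout the region.
\end{proof}

\section{Outgoing Waves Are Rarefactive}

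In Sections 3--5 all solutions are global. We first need a version of Lax's calculation that does not differentiate $b$. We get it from a solution of the Euler--Poisson--Darboux equation, of the kind used in Riemann's method. On $s=\bar s$ this solution reduces to Lax's integrating factor $w^\nu$.

\begin{lemma}\label{strip}
Let $t_1(x)<t_2(x)$ be forward characteristics over an interval of $x$. Suppose that $|s-\bar s|\le\delta_0w$ between them, for a constant $\bar s$. Then there is a $C^1$ function $E(x)$ with
\[
0<E\le C\int_{t_1(x)}^{t_2(x)}w^\nu\,dt,\qquad
\big|E'-G(t_2(x),x)+G(t_1(x),x)\big|\le C|b|E,
\]
where $G=\vartheta\,(\bar s-s)\,w^{-\nu-1}$ for a function $\vartheta$ with $1/C\le\vartheta\le C$.
\end{lemma}

\begin{proof}
The Legendre functions $P_\nu$ and $P_{\nu-1}$ are analytic near $\zeta=1$, equal $1$ there, and satisfy
\[
\zeta P_\nu'-P_{\nu-1}'=\nu P_\nu,\qquad P_\nu'-\zeta P_{\nu-1}'=\nu P_{\nu-1}.
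\]
Put $\zeta=(\bar s-u)/w=1+(\bar s-s)/w$, $Q=w^\nu P_\nu(\zeta)$ and $F=w^{-\nu}P_{\nu-1}(\zeta)$. The two identities say that $F_u=w^{-d}Q_w$ and $F_w=w^{-d}Q_u$. Write $c=k(x)w^d$, where $k$ lies between positive constants. By \eqref{uw},
\[
Q_x+F_t/k=bwQ_w .
\]
For small $\delta_0$ we have $\frac12w^\nu\le Q\le2w^\nu$ and $|wQ_w|\le CQ$. So $E=\int_{t_1}^{t_2}Q\,dt$ has the stated properties, with
\[
G=Q/c-F/k=k^{-1}w^{-\nu}(P_\nu-P_{\nu-1})(\zeta).
\]
This has the required form, because $P_\nu-P_{\nu-1}$ vanishes at $1$ with derivative $\nu>0$.
\end{proof}

Let $\Omega_\xi$ be the region on and to the right of $\Gamma_\xi^+$. Characteristics traced to the past from $\Omega_\xi$ stay in $\Omega_\xi$. If $w$ is bounded on $\Gamma^+_\xi$, then by \eqref{sr} $s$ has a limit $s^\infty(\xi)$ along it as $t\to\infty$. We define $r^\infty(\eta)$ in the same way. A characteristic is \emph{trapped} if $x$ is bounded on it; otherwise it \emph{escapes}.

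Let $\ell$ be the Eulerian position, so that $\ell_x=\tau>0$ and $\ell_t=u$. Along $\Gamma_\xi^+$ we have $d\ell/dt=s+\frac{\gamma-3}2w$. If $\Gamma_\xi^+$ is trapped, then $\int_0^\infty w^d\,dt<\infty$ on it, so the time average of $w$ tends to zero by H\"older's inequality. Hence
\begin{equation}\label{trap}
s^\infty(\xi)=\lim_{t\to\infty}\ell/t\qquad\text{along a trapped }\Gamma_\xi^+ .
\end{equation}

\begin{lemma}\label{mono}
If $|u|+w\le M$ in $\Omega_{\xi_0}$ for some $M$, then $s^\infty$ is nondecreasing on $[\xi_0,\infty)$.
\end{lemma}

\begin{proof}
At a point of $\Gamma_\xi^+$ with $x\ge X\ge0$ we have $|s-s^\infty(\xi)|\le M\eps(X)$. Characteristics depend continuously on their labels, so $s^\infty$ is continuous at every escaping label. Let $\xi_0\le\xi_1<\xi_2$. If $\xi_1$ escapes, so does $\xi_2$. This leaves three cases.

\emph{Both are trapped.} Then $s^\infty(\xi_1)\le s^\infty(\xi_2)$ by \eqref{trap}, since $\ell_x>0$.

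\emph{Both escape.} Suppose that $s^\infty(\xi_1)=\bar s+D$ and $s^\infty(\xi_2)=\bar s-D$ with $D>0$. For small $\delta\in(0,D/4)$, choose $[\xi',\xi'']\subset(\xi_1,\xi_2)$ on which $|s^\infty-\bar s|\le\delta$, with $s^\infty(\xi')=\bar s+\delta$ and $s^\infty(\xi'')=\bar s-\delta$. Take a point between $\Gamma^+_{\xi'}$ and $\Gamma^+_{\xi''}$ with $x$ large. Its backward characteristic, traced to the past, meets $\Gamma^+_{\xi_2}$, where $r<s\le\bar s-D+M\eps(x)$. So at our point
\[
r\le\bar s-D+2M\eps(x),\qquad |s-\bar s|\le\delta+M\eps(x).
\]
For large $x$ this gives $w\ge D/4$ and $|s-\bar s|\le2\delta\le\delta_0w$, so Lemma \ref{strip} applies. We have $s\ge\bar s+\delta/2$ on the upper curve $\Gamma^+_{\xi'}$, and $s\le\bar s$ on the lower one. Thus $E'\le-\kappa+C|b|E$ for all large $x$, with some $\kappa>0$. Since $b\in L^1$, this contradicts $E>0$.

\emph{Only $\xi_2$ escapes.} Let $\xi_*\in[\xi_1,\xi_2]$ be the infimum of the escaping labels. If $\xi_*$ escapes, use the first two cases and continuity at $\xi_*$. Otherwise take $X>\max(\xi_2,0)$ to the right of all of $\Gamma^+_{\xi_*}$. For large $t$ we have $\xi(t,X)\in(\xi_*,\xi_2]$, and so, by the second case,
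\[
u(t,X)<s(t,X)\le s^\infty(\xi_2)+M\eps(X).
\]
By \eqref{trap}, $s^\infty(\xi_1)\le\limsup \ell(t,X)/t\le s^\infty(\xi_2)+M\eps(X)$. Let $X\to\infty$.
\end{proof}

An $L^\infty$ estimate for $C^1$ solutions is stated in \cite{CYZ}. We need one only for global solutions, and we derive it independently from Lemma \ref{mono}.

\begin{lemma}\label{bound}
Every global solution satisfies $|u|+w\le M:=CM_0$. Hence $s^\infty$ and $r^\infty$ are bounded and nondecreasing on $\R$.
\end{lemma}

\begin{proof}
Choose $-\infty=x_n<\dots<x_1<x_0=+\infty$ with $\int_{x_j}^{x_{j-1}}|b|\le\frac12$. We show by induction that $|u|+w\le2^jM_0$ for $x\ge x_j$. For $j=0$ there is nothing to prove. Take a point $(T,x)$ with $x_j\le x\le x_{j-1}$. Let $\xi$ be its forward label, and put $\Omega=\Omega_\xi\cap\{x_j\le x\le x_{j-1}\}$.

For $t\ge T$ the region $\Omega_\xi$ lies in $x\ge x_j$. From a point of $\Omega$ with $t\ge T$, trace both characteristics to the past until $t=T$ or $x=x_{j-1}$. By \eqref{sr}, the supremum of $|u|+w$ on $\Omega\cap\{T\le t\le T'\}$, which is finite, is at most half of itself plus a number independent of $T'$. So the solution is bounded in $\Omega_\xi$. Lemma \ref{mono} now gives $s^\infty\le\limsup_{x\to\infty}s_0\le M_0$ on $[\xi,\infty)$.

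Let $\mu=\sup_\Omega(|u|+w)$. A backward characteristic traced to the past stays in $\Omega$ until $t=0$ or $x=x_{j-1}$. A forward characteristic traced to the \emph{future} either reaches $x=x_{j-1}$, or stays in $\Omega$ and has $s^\infty\le M_0$. Therefore both $-r$ and $s$ are at most $2^{j-1}M_0+\mu/2$ in $\Omega$, and $\mu\le2^jM_0$.
\end{proof}

\section{Far-Field States}\label{far}

For $x\ge X\ge0$ and all $t$, \eqref{sr} gives
\begin{equation}\label{tail}
|s-s^\infty(\xi(t,x))|\le M\eps(X),\qquad |r-r_0(\eta(t,x))|\le M\eps(X).
\end{equation}
Taking $t=0$, we see that $s_0(x)\to s_+:=\sup s^\infty$ as $x\to+\infty$. As $t\to\infty$, $s^\infty(\xi(t,X))$ decreases to a limit $s_X\le s_+$, which is nondecreasing in $X$. Hence
\begin{equation}\label{sX}
\begin{gathered}
s_X-M\eps(X)\le s\le s_++M\eps(X)\quad\text{for }x\ge X,\\
\limsup_{t\to\infty}|s(t,X)-s_X|\le M\eps(X).
\end{gathered}
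\end{equation}
By reflection, there is a number $r_X$ with
\begin{equation}\label{rX}
\limsup_{t\to\infty}|r(t,-X)-r_X|\le M\eps(X).
\end{equation}

It remains to control the incoming waves. A rarefaction that comes from far away has spread out by the time it arrives. The next lemma shows that it therefore crosses the entropy profile as it would cross a contact discontinuity.

\begin{lemma}\label{cross}
Let $0<\delta\le\delta_2$, $A\ge1$ and $X>0$, with $A\eps(X)\le\delta$. There is $R>X$, depending only on $\delta,A,X$, the gas and $S$, with the following property. Let $\bar s-\bar r=2\bar w>0$ and $R\le\eta_1<\eta_2$, and suppose that:
\begin{enumerate}
\item[(a)] $r_0(\eta_1)=\bar r-2\delta\bar w$, $r_0(\eta_2)=\bar r+2\delta\bar w$, and $|r_0-\bar r|\le2\delta\bar w$ on $[\eta_1,\eta_2]$;
\item[(b)] $\Gamma^-_{\eta_1}$ and $\Gamma^-_{\eta_2}$ reach $x=X$, at times $t_1<t_2$, and between them in $x\ge X$ we have $w\le A\bar w$ and $s\ge\bar s-\delta\bar w$;
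\item[(c)] $s(t,X)\le\bar s+\delta\bar w$ for $t_1\le t\le t_2$.
\end{enumerate}
Then, at $t=(t_1+t_2)/2$,
\[
|r(t,-X)-\bar s+\theta\bar w|\le C\delta\bar w,\qquad\text{where }\theta=1+a(-X)/a(X).
\]
\end{lemma}

\begin{proof}
In the region in (b), $r$ changes by at most $\delta\bar w$ along each backward characteristic. So $|r-\bar r|\le3\delta\bar w$ and $w\ge\bar w/2$ there. Moreover $r\le\bar r-\delta\bar w$ on the lower curve, and $r\ge\bar r+\delta\bar w$ on the upper one. For $X\le x\le\eta_1$, the mirror image of Lemma \ref{strip} gives
\[
-E'\ge C^{-1}\delta A^{-\nu-1}\bar w^{-\nu}-C|b|E .
\]
We integrate this and use $E(X)\le C(A\bar w)^\nu(t_2-t_1)$, to obtain
\[
t_2-t_1\ge C^{-1}\delta A^{-d-1}(R-X)\,\bar w^{-d}.
\]
On $x=X$, $t_1\le t\le t_2$, the state is within $C\delta\bar w$ of $\bar u=\bar s-\bar w$, $\bar h=\bar w/a(X)$. If $R$ is large, Lemma \ref{side} gives the same at $x=-X$, $t=(t_1+t_2)/2$. Finally, $\bar u-a(-X)\bar h=\bar s-\theta\bar w$.
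\end{proof}

\subsection{Proof of Theorem \ref{T2}(i)}

Suppose that $r_0$ has no limit at $+\infty$. Choose numbers with
\[
\liminf r_0<\bar r_1<\bar r_2<\limsup r_0=:\bar r_2+D .
\]
Put $A=4M/D$. Take $\delta$ small, and then $X$ large.

If some $\Gamma^-_\eta$ stayed in $x>X$, so would all those to its right. We would then have $|r_0-r^\infty|\le M\eps(X)$ near $+\infty$. This is impossible for large $X$, because $r^\infty$ is monotone. So every $\Gamma_\eta^-$ with $\eta\ge X$ reaches $X$, and the arrival time tends to infinity with $\eta$. Since $s>r$, \eqref{tail} and \eqref{sX} give $s_X\ge\bar r_2+D-2M\eps(X)$. Hence
\[
\bar w_i:=(s_X-\bar r_i)/2\in[D/4,M],\qquad i=1,2.
\]
For $\bar s=s_X$ and $\bar r=\bar r_i$, there are intervals satisfying (a) of Lemma \ref{cross} arbitrarily far to the right. By \eqref{sX}, those far enough to the right also satisfy (b) and (c). The lemma and \eqref{rX} give
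\[
|r_X-s_X+\theta\bar w_i|\le C\delta M+M\eps(X),\qquad i=1,2.
\]
Subtracting and using $\theta\ge1$, we get $\bar r_2-\bar r_1\le 4M(C\delta+\eps(X))$, a contradiction. So $r_0$ has a limit $r_+$ at $+\infty$. Together with the mirror statement, this proves that $(u_\pm,h_\pm)$ exist.

Let $s_R=\lim_{X\to\infty}s_X\le s_+$, and define $(u_R,h_R)$ by $u_R+a_+h_R=s_R$ and $u_R-a_+h_R=r_+$. By \eqref{tail} and \eqref{sX},
\[
\lim_{X\to\infty}\limsup_{t\to\infty}\big(|u(t,X)-u_R|+|h(t,X)-h_R|\big)=0 .
\]
Thus $0\le h_R\le h_+$ and $u_+-u_R=a_+(h_+-h_R)$. On the left we get in the same way a state $(u_L,h_L)$ with $0\le h_L\le h_-$ and $u_L-u_-=a_-(h_--h_L)$. Now average in time the identities
\[
\frac d{dt}\int_{-X}^X\tau\,dx=u(t,X)-u(t,-X),\qquad
\frac d{dt}\int_{-X}^Xu\,dx=p(t,-X)-p(t,X),
\]
and then let $X\to\infty$. Since $\tau>0$, the first gives $u_R\ge u_L$. Since $u$ is bounded, the second gives $h_R=h_L=:h_*$. Therefore
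\begin{equation}\label{split}
\Delta=(u_R-u_L)+a_+(h_+-h_*)+a_-(h_--h_*),
\end{equation}
and all three terms are nonnegative. This implies \eqref{noshock}. \qed

\medskip
To see that \eqref{noshock} is sharp, let $S$ be constant on $x\le-1$ and on $x\ge1$. Take far-field states that satisfy \eqref{noshock}, with $h_\pm>0$ and $\Delta<a_+h_++a_-h_-$. Then \eqref{split} can be solved with $u_R=u_L$ and $0<h_*\le\min(h_+,h_-)$. Put the stationary state $(u_R,h_*)$ on $[-2,2]$, and join it to the far-field states by smooth outgoing simple rarefaction waves. This gives a global solution.

\section{Solutions with Weak Outgoing Waves}

We begin with a uniqueness result for the linearized equations. It does not assume finite energy.

\begin{lemma}\label{linear}
Let $g\in L^1(\R)$ be continuous. Let $\sigma_\pm$ be bounded and continuous on $[0,\infty)\times\R$, with
\begin{align*}
\sigma_+(t,Y)&=\int_Y^\infty g(Y')\,\sigma_-(t+Y'-Y,Y')\,dY',\\
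\sigma_-(t,Y)&=-\int_{-\infty}^Y g(Y')\,\sigma_+(t+Y-Y',Y')\,dY'.
\end{align*}
Then $\sigma_\pm\equiv0$.
\end{lemma}

\begin{proof}
After mollifying in $t$ we may assume that $\sigma_\pm\in C^1$. Then $e=\sigma_+^2+\sigma_-^2$ and $j=\sigma_+^2-\sigma_-^2$ satisfy
\[
e_t+j_Y=0,\qquad j_t+e_Y=-4g\sigma_+\sigma_- .
\]
Put $\Lambda=\exp(2\|g\|_1)$, and fix $X$ so that $\epsilon=\int_{|Y|\ge X}|g|$ satisfies $32\Lambda\epsilon^2\le1$. For $I=[t_1,t_2]$ let
\begin{gather*}
n_I(Y)=\int_Ie\,dt,\qquad \mathcal E(t)=\int_{-X}^Xe\,dY,\\
O_I=\int_I\big(\sigma_+^2(t,X)+\sigma_-^2(t,-X)\big)\,dt .
\end{gather*}
The first identity gives $n_I(X)+n_I(-X)+\mathcal E(t_1)=2O_I+\mathcal E(t_2)$. The second gives $|n_I'|\le2|g|n_I+e(t_1,Y)+e(t_2,Y)$. By Gronwall's inequality,
\begin{equation}\label{flux}
\sup_{|Y|\le X}n_I(Y)\le2\Lambda\big(O_I+\mathcal E(t_2)\big).
\end{equation}
Let $N_T$ be the supremum of $n_I(Y)^{1/2}$ over all $Y$ and all $I$ of length at most $T$. Let $N_T^*$ be the same supremum restricted to $|Y|\le X$. Minkowski's inequality along the characteristics gives $O_I\le2\epsilon^2N_T^2$ for such $I$. It also gives $N_T\le N_T^*+2\epsilon N_T$, so that $N_T\le2N_T^*$. Now \eqref{flux} yields
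\[
N_T^2\le\tfrac12N_T^2+8\Lambda\sup\mathcal E .
\]
So $N_\infty=\sup_TN_T$ is finite, and $\mathcal E\in L^1(0,\infty)$. Apply \eqref{flux} again with $t_1=0$, and let $t_2\to\infty$ along a sequence on which $\mathcal E\to0$. This gives $N_\infty^2\le\frac12N_\infty^2$.
\end{proof}

\begin{lemma}\label{nodecay}
For a global solution, let $\omega(t)$ be the supremum of $|u|+|h-1|$ over $[t,\infty)\times\R$. There is $\delta_3>0$ such that $\omega(0)\le\delta_3$ implies $\omega(\infty)\ge\delta_3\,\omega(0)$.
\end{lemma}

\begin{proof}
Otherwise there are global solutions with the same entropy such that $0<\omega_n(0)=:\lambda_n\to0$ and $\omega_n(\infty)=o(\lambda_n)$. Let $\sigma^n_\pm$ be the variables in \eqref{sigma} for $(\bar u,\bar h)=(0,1)$, divided by $\lambda_n$. The supremum of $|\sigma_+^n|+|\sigma_-^n|$ lies between positive constants. All characteristics escape, so uniformly in $(t,x)$
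\begin{equation}\label{inteq}
\sigma_+^n=\int_x^\infty\frac b2\,\sigma_-^n\,dx'+o(1),\qquad
\sigma_-^n=-\int_{-\infty}^x\frac b2\,\sigma_+^n\,dx'+o(1).
\end{equation}
The integrals are taken along the forward and backward characteristics through $(t,x)$, respectively.

For $x\ge X$ we have $|\sigma_+^n|\le C\eps(X)+o(1)$, and $\sigma_-^n$ is within $C\eps(X)$ of a value that it takes later on $x=X$. The mirror statement holds for $x\le-X$. So for a fixed large $X$ there are points $(t_n,x_n)$ with $|x_n|\le X$ at which $|\sigma^n_+|+|\sigma^n_-|$ is bounded away from zero. We translate time so that $t_n=0$. This preserves \eqref{inteq} and the upper bounds.

We claim that a subsequence of $\sigma_\pm^n$ converges locally uniformly on $t\ge0$. By the momentum equation there is $\Psi_n$ with
\[
\partial_x\Psi_n=u/\lambda_n,\qquad\partial_t\Psi_n=-(p-K_p)/\lambda_n,\qquad\Psi_n(0,0)=0 .
\]
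These functions are uniformly Lipschitz, so we may assume that they converge locally uniformly. We have $p-K_p=K_c(h-1)+O(\lambda_n^2)$ and $c=K_c/a+O(\lambda_n)$. Hence, along a forward characteristic,
\[
d\Psi_n/dx=\sqrt a\,\sigma_-^n+O(\lambda_n).
\]
For any $\varphi\in C^1_c(\R)$, integration by parts in \eqref{inteq} now gives
\[
\sigma_+^n(t,x)=-\varphi(x)\Psi_n(t,x)-\int_x^\infty\varphi'\,\Psi_n\,dx'
+O\Big(\Big\|\frac b{2\sqrt a}-\varphi\Big\|_1\Big)+o(1).
\]
The characteristics converge locally uniformly to the curves $t\mp Y=\text{const}$, where $dY=a\,dx/K_c$. So the first two terms converge locally uniformly. The third can be made arbitrarily small by the choice of $\varphi$. The same argument applies to $\sigma^n_-$, and the claim follows.

The limit is not zero. By dominated convergence in \eqref{inteq}, it satisfies the hypotheses of Lemma \ref{linear} with $g\,dY=\frac12b\,dx$. This is a contradiction.
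\end{proof}

\subsection{Proof of Theorem \ref{T2}(ii)}

We prove that, for a small constant $\delta_4$,
\begin{equation}\label{close}
|u-u_+|+|h-h_+|\le C\Delta\qquad\text{if }\Delta<\delta_4h_+ .
\end{equation}
This suffices. Indeed, by reflection we may assume $h_+\ge h_-$. If $\Delta<\delta_4h_+$, then (ii) follows from \eqref{close} and $h_+\le CM_0$. Otherwise it follows from Lemma \ref{bound}.

By the symmetries in Section 2 we may take $(u_+,h_+)=(0,1)$. By \eqref{split}, $s_+-s_R=2a_+(h_+-h_*)\le2\Delta$ and $|u_-|+|h_--1|\le C\Delta$. Let $\Delta<\Delta'<\delta_4$. By \eqref{tail}, \eqref{sX} and their mirror images, there is $X$ such that $|u|+|h-1|\le C\Delta'$ for $|x|\ge X$ and all $t$. Lemma \ref{side} extends this to $|x|\le X$ for large $t$. Letting $\Delta'\to\Delta$, we get $\omega(\infty)\le C\Delta$, which is less than $\delta_3^2$ if $\delta_4$ is small.

The function $\omega$ is continuous. Indeed, by \eqref{sr} and the boundedness of $c$, the solution tends to its far-field states uniformly on bounded time intervals. If $\omega(0)>\delta_3$, there would be a time at which $\omega=\delta_3$. Lemma \ref{nodecay}, applied from that time, would give $\omega(\infty)\ge\delta_3^2$. So $\omega(0)\le\delta_3$, and the lemma gives $\omega(0)\le C\Delta/\delta_3$. \qed

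\subsection{Proof of Theorem \ref{T2}(iii)}

By (ii), we only have to exclude the case $h_\pm=0$, $\Delta=0$. We may take $u_\pm=0$. Then $s_R=s_+=r_+=0$, so $s^\infty=0$ at every escaping label. By \eqref{tail} and \eqref{sX}, $\sup_t|u(t,\pm X)|\to0$ as $X\to\infty$. So \eqref{trap} gives $s^\infty=0$ at the trapped labels as well. In the same way, $r^\infty\equiv0$.

Fix $\delta\le\min(\delta_2,\frac14)$ so that $C\delta\le\frac12$ in Lemma \ref{cross}. Fix $X$ with $\eps:=\eps(X)\le\delta/4$. For $\eta\ge X$, let $D_\eta$ be the set of points with $x\ge X$ that lie on or to the right of $\Gamma_\eta^-$. Put
\[
\mu=\sup_{D_\eta}w>0,\qquad \phi=\sup_{[\eta,\infty)}(-r_0).
\]
Forward characteristics traced to the future, and backward ones traced to the past, stay in $D_\eta$. So $|s|\le\eps\mu$ and $-r\le\phi+\eps\mu$ in $D_\eta$, which gives $\mu\le\phi$. If $\Gamma_\eta^-$ never reached $X$, then $r^\infty=0$ would give $|r|\le\eps\mu$ in $D_\eta$, and hence $\mu\le\eps\mu$. So all these characteristics reach $X$.

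Let $W_\pm(t)>0$ be the supremum of $w(t',x)$ over $t'\ge t$, $\pm x\ge X$. For large $t$, take $\eta=\eta(t,X)$, which is then large. Note that $W_+(t)\le\mu\le\phi$. We apply Lemma \ref{cross} with
\[
\bar s=0,\qquad\bar r=-\phi/2,\qquad\bar w=\phi/4,\qquad A=4 .
\]
An interval satisfying (a) exists in $[\eta,\infty)$, because $r_0\to0$. Conditions (b) and (c) follow from $|s|\le\eps\mu$ and $\mu\le\phi$. We obtain a time $t'\ge t$ with $r(t',-X)\le-\phi/8$. On the other hand, $r^\infty=0$ gives $|r(t',-X)|\le\eps W_-(t)$. Thus $W_+(t)\le8\eps W_-(t)$ for all large $t$. By reflection, $W_-(t)\le8\eps W_+(t)$ for all large $t$. Since $8\eps\le\frac12$, this is impossible. \qed

\section{Singularity Formation}

Under Assumptions 1 and 2 there is a unique local $C^1$ solution. It can be continued as long as $u,\rho,\tau,u_x,\tau_x$ stay bounded, and it is $C^2$ if the data are; see \cite{LY}.

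Suppose that $u_x$ and $p_x$ are bounded on $[0,T)\times\R$, with $T<\infty$. Then $\tau$ and $u$ are bounded by \eqref{euler}. Along forward characteristics $d(u/a+h)/dx=-bu/a$, so $h$ and $\rho$ are bounded. The pressure law then bounds $\tau_x$. Therefore either the solution is global, or $\|u_x\|_\infty+\|p_x\|_\infty$ blows up in finite time.

\subsection{Proof of Theorem \ref{T1}(a)}

If the solution is global and $\Delta\le0$, Theorem \ref{T2} shows that $\Delta=0$ and that the solution is stationary. Conversely, constant $u_0$ and $p_0$ give a stationary solution, which has $\alpha=\beta=0$. Finally, suppose that $\alpha,\beta\ge0$ initially. Then $u_0'=(\alpha+\beta)/2\ge0$, so $\Delta\le0$ forces $\alpha=\beta=0$, and $u_0$ and $p_0$ are constant. \qed

\subsection{Proof of Theorem \ref{T1}(b)}

Constants may now depend on the same quantities as $N$. We assume that the solution is global, and prove that initially $\alpha\ge-C\sqrt\Delta$. The bound for $\beta$ follows by reflection.

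Put $H=h^{\nu+1}$. After division by $c$, the Riccati equations of \cite[Theorem 1.3]{Chen} for $C^2$ solutions read
\begin{equation}\label{ric}
\frac{dy}{dx}=BH-\frac{Ay^2}H\quad\text{(forward)},\qquad
-\frac{dq}{dx}=BH-\frac{Aq^2}H\quad\text{(backward)},
\end{equation}
where
\[
y=\lambda h^\nu\alpha+fH,\qquad q=\lambda h^\nu\beta-fH .
\]
Here $\lambda,A,B,f$ are functions of $x$ determined by the entropy. The functions $\lambda$ and $A$ are positive multiples of powers of $m$, while $|f|\le C|m_x|$ and $|B|\le C(|m_{xx}|+m_x^2)$. The stationary solution with $h=1$ shows that $f'=B-Af^2$.

First let $\Delta\le\Delta_0$, where $\Delta_0$ is small. By \eqref{close}, $|H-H_+|\le C\Delta$, where $H_+=h_+^{\nu+1}$. So $H$ lies between positive constants, and all characteristics escape. The function $v=y-fH_+$ satisfies
\[
\frac{dv}{dx}=\Big(B+\frac{Af^2H_+}H\Big)(H-H_+)-\frac{2AfH_+}H\,v-\frac AH\,v^2 .
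\]
The coefficient of $v$ is integrable. Multiplying $v$ by an integrating factor that lies between positive constants, we get $\hat v$ with $d\hat v/dx\le C\Delta-\hat v^2/C$. Since $\hat v$ stays finite on a half-line, $\hat v\ge-C\sqrt\Delta$. Hence $\lambda h^\nu\alpha=v-f(H-H_+)\ge-C\sqrt\Delta$.

For $\Delta\ge\Delta_0$ it suffices to show that initially $y\ge-C$. This is the type of estimate found in \cite{CPZ,CCZ}, and we include a short proof. By Lemma \ref{bound}, there is $N_0>0$ with $2|B|H^2\le AN_0^2$. By \eqref{ric}, $q$ is bounded above. Suppose that $y(0,\xi)<-N_0$. Then $dy/dx\le-Ay^2/(2H)$ on all of $\Gamma_\xi^+$, so $\int dx/H<\infty$ on it. Hence $\Gamma_\xi^+$ is trapped, with $x\to x_*<\infty$ and $\liminf H=0$. Along it,
\[
\frac{dH}{dx}=-\frac{(\nu+1)h^\nu\beta}{a}=-\frac{(\nu+1)(q+fH)}{a\lambda}
\]
is bounded below. So $H=O(x_*-x)$, which contradicts $\int dx/H<\infty$. \qed

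\section{Localized Time-Periodic Solutions}

We evolve time-periodic data in the $x$ direction, and choose the entropy as we go. A small oscillation of the entropy with wave number $2k$ and a suitable phase damps the $k$-th harmonic. This is the resonance of von Neumann and Wigner \cite{vNW}; see \cite{Simon} for a linear construction with many frequencies. Here the nonlinearity keeps producing new harmonics. We damp more of them on each successive dyadic interval, and control the rest by the shrinking analytic norms of the Cauchy--Kovalevskaya method.

\subsection{Proof of Theorem \ref{T3}}

In this proof, constants depend only on the gas and on a fixed cutoff function.

\emph{Step 1: the equations.} Let $\bar p$ be the pressure at which $K_ch^d=1$, so that $c^{-2}=a^2(p/\bar p)^{-1-1/\gamma}$. Put
\[
dY=a\,dx,\qquad g=\frac{a_Y}{2a},\qquad v=a^{-1/2}u,\qquad P=a^{1/2}(p-\bar p).
\]
Then \eqref{euler} is equivalent to
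\begin{equation}\label{Pv}
P_Y=gP-v_t,\qquad v_Y=-gv-P_t-F_t,
\end{equation}
where
\[
F=\int_0^P\Big[\Big(1+\frac{P'}{\sqrt a\,\bar p}\Big)^{-1-1/\gamma}-1\Big]dP' .
\]
We seek $P=\sum_{k\ge1}P_k\cos kt$ and $v=\sum_{k\ge1}v_k\sin kt$. With $F=\sum_{k\ge0}F_k\cos kt$ and $Z_k=P_k+iv_k$, the system becomes
\begin{equation}\label{Z}
Z_k'=ikZ_k+g\overline{Z_k}+ikF_k,\qquad k\ge1 .
\end{equation}
Let $\|Z\|_\kappa=\sum e^{\kappa k}|Z_k|$ and $|Z|_\kappa=\sum ke^{\kappa k}|Z_k|$. Cosine series form a Banach algebra under $\|\cdot\|_\kappa$, and $|f_1f_2|_\kappa\le|f_1|_\kappa\|f_2\|_\kappa+\|f_1\|_\kappa|f_2|_\kappa$. The power series of $F$ in $P$ begins at second order. So, for $\frac12\le a\le2$ and small $\|Z\|_\kappa$,
\begin{equation}\label{F}
|F|_\kappa\le C\|Z\|_\kappa|Z|_\kappa .
\end{equation}

Fix a large integer $n_0$. At $Y=2^{n_0}$ prescribe $a=1$, $v=0$ and $P=e^{-2}(n_0!)^{-1}\cos t$. We construct $g$ and $Z$ successively on the intervals $[2^n,2^{n+1}]$, $n\ge n_0$, in such a way that
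\begin{equation}\label{ind}
\|Z(2^n)\|_{1+1/n}\le1/n! .
\end{equation}
This holds for $n=n_0$. Assume that it holds for $n$, and write $L=2^n$.

\emph{Step 2: the entropy.} Fix $\chi\in C_c^\infty(1,2)$ with $\chi\ge0$ and $\int\chi=1$. Put $J=n^3$ and $\lambda=2\log n$. Let $\theta_j$ be an argument of $Z_j(L)$, chosen arbitrarily if $Z_j(L)=0$. On $[L,2L]$ define
\[
g(Y)=-\frac{2\lambda}L\,\chi(Y/L)\sum_{j=1}^J\cos\big(2j(Y-L)+2\theta_j\big).
\]
For $k\ge0$ write $ge^{-2ik(Y-L)}=\mu_k+\psi_k'$, where $\psi_k(L)=0$ and
\[
\mu_k=-\frac\lambda L\,\chi(Y/L)\,e^{2i\theta_k}\quad\text{for }1\le k\le J,\qquad\mu_k=0\quad\text{otherwise}.
\]
Every exponential in $\psi_k'$ has frequency at least $2$ in modulus. Integration by parts gives $|\psi_k|\le C\lambda J/L$, uniformly in $k$. The case $k=0$ shows that $\log a$ oscillates by at most $Cn^42^{-n}$ on $[L,2L]$. Hence $a$ stays in $[\frac12,2]$ if $n_0$ is large.

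\emph{Step 3: the linear flow.} Let $T_k(Y)$ be the real-linear solution map of $Z'=ikZ+g\overline Z$, with $T_k(L)$ the identity. For a solution $Z$, put $U=e^{-ik(Y-L)}Z$, so that $U'=(\mu_k+\psi_k')\overline U$. We integrate the second term by parts and use $|U'|\le C\lambda JL^{-1}|U|$. This gives
\[
U(Y)=U(L)+\int_L^Y\mu_k\overline U+O(\lambda^2J^2/L)\sup|U| .
\]
Since $\int|\mu_k|\le\lambda$ and $e^\lambda=n^2$, Gronwall's inequality gives $\sup|U|\le2n^2|U(L)|$ for large $n$. It also shows that $U$ differs from the solution of $V'=\mu_k\overline V$, $V(L)=U(L)$, by at most
\[
Cn^4\lambda^2J^2L^{-1}|U(L)|\le n^{-2}|U(L)| .
\]
If $k\le J$ and $U(L)=Z_k(L)$, the choice of $\theta_k$ gives $V(2L)=n^{-2}Z_k(L)$. Also $\det T_k=1$, since the equation has trace zero. So in the operator norm
\begin{equation}\label{T}
\|T_k\|=\|T_k^{-1}\|\le2n^2\ \ (k\ge1),\qquad
|T_k(2L)Z_k(L)|\le\frac2{n^2}|Z_k(L)|\ \ (k\le J).
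\end{equation}

\emph{Step 4: the nonlinear flow.} Put $Z_k=T_kW_k$, so that \eqref{Z} becomes $W_k'=T_k^{-1}(ikF_k)$. We first truncate this system to finitely many modes. Let $\kappa(Y)$ decrease linearly from $\kappa_0=1+\frac1n$ at $L$ to $\kappa_1=1+\frac1{n+1}$ at $2L$. Thus $|\kappa'|=1/(n(n+1)2^n)$. As long as $\|W\|_\kappa\le2/n!$, \eqref{F} and \eqref{T} give, for large $n$,
\[
\|W'\|_\kappa\le Cn^6\|W\|_\kappa|W|_\kappa\le n^{-4}|\kappa'|\,|W|_\kappa .
\]
It follows that $\frac d{dY}\|W\|_{\kappa(Y)}\le-\frac12|\kappa'||W|_\kappa$ almost everywhere. So the solution exists on $[L,2L]$, with $\int|\kappa'||W|_\kappa\,dY\le2/n!$ and
\begin{equation}\label{W}
\|W(Y)\|_{\kappa(Y)}\le\frac1{n!},\qquad\|W(2L)-W(L)\|_{\kappa_1}\le\frac{2}{n^4\,n!}.
\end{equation}
These bounds do not depend on the truncation. Each $W_k$ is uniformly Lipschitz, and $\kappa_1>1$. So a subsequence of the truncated solutions converges in $\|\cdot\|_1$, uniformly in $Y$. The limit solves the full system, and it satisfies \eqref{W} by Fatou's lemma.

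We now write $Z(2L)=T(2L)Z(L)+T(2L)\big(W(2L)-W(L)\big)$, and split the first term into the modes $k\le J$ and $k>J$. By \eqref{T} and \eqref{W},
\[
\|Z(2L)\|_{\kappa_1}\le\Big(\frac2{n^2}+2n^2e^{-(\kappa_0-\kappa_1)J}+\frac4{n^2}\Big)\frac1{n!}\le\frac1{(n+1)!}
\]
for large $n$, because $(\kappa_0-\kappa_1)J\ge n/2$. This is \eqref{ind} for $n+1$.

\emph{Step 5: conclusion.} The function $g$ is smooth on $[2^{n_0},\infty)$, since it vanishes near every $2^n$. On $[2^n,2^{n+1}]$ we have
\[
|\log a-\log a(\infty)|\le\frac{Cn^4}{2^n},\qquad
|\partial_Y^jg|\le\frac{C_jn^{3j+4}}{2^n},\qquad
\|Z\|_1\le\frac{2n^2}{n!}.
\]
The last bound shows that $P$, $v$ and their $t$ derivatives decay faster than any power of $Y$. By \eqref{Pv}, so do all their derivatives. Define $x=\int_{2^{n_0}}^Ya^{-1}\,dY'$ and $S=2\gamma c_v\log a$. This gives a solution of \eqref{euler} on $x\ge0$ with the stated decay.

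We have $u(t,0)=0$, and $S$ is constant near $x=0$. Extend $u$ as an odd function of $x$, and $p$ and $S$ as even functions. Then $u$, $p$ and all their $t$ derivatives are continuous across $x=0$. The equations $u_x=-p_t/c^2$ and $p_x=-u_t$ hold on both sides, and they give the continuity of all other derivatives by induction. Finally, $u_0\equiv0$ because $u$ is odd in $t$, and the solution is not stationary because $p(t,0)$ is not constant. \qed

\end{document}
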